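\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\BE}{\mathbb E}
\newcommand{\BP}{\mathbb P}
\newcommand{\tO}{\tilde{O}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\Live}{\textup{\textsc{Live}}}
\newcommand{\In}{\textup{\textsc{In}}}
\newcommand{\Draw}{\textup{\textsc{Draw}}}
\newcommand{\Trial}{\textup{\textsc{Trial}}}
\newcommand{\Find}{\textup{\textsc{Find}}}

\title{Graph Spanners with Local Computation:\\ Optimal Algorithms for Every Constant Stretch}
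\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study local computation algorithms (LCAs) for spanners, which decide whether a given edge belongs to a fixed sparse spanner after probing a small part of the graph. Every graph on $n$ vertices has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges, but LCAs that attain this trade-off on general graphs with $o(n)$ probes were known only for $k=2$ and $k=3$~\cite{PRVY19,ACLP23}. We settle the probe complexity for every constant $k$, up to polylogarithmic factors. Specifically, we give an LCA for $(2k-1)$-spanners with $\tO(n^{1+1/k})$ edges that makes $\tO(n^{1-1/k})$ probes per query, with no assumption on the degrees. We also prove a matching lower bound, which holds even if only connectivity must be preserved. The previous lower bound did not exceed $\Omega(\sqrt n)$. More generally, $\tilde\Theta(n^2/M)$ probes are necessary and sufficient for $\tO(M)$ edges, for every $M\ge n^{1+1/k}$. The algorithm resembles the peeling and hitting set approach that Chen, Narayanan, and Xu~\cite{CNX22} used for private shortest path distances.
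\end{abstract}

\section{Introduction}\label{sec:intro}

A standard way to cope with a very large graph is to replace it by a sparse subgraph with roughly the same distances. A subgraph $H$ of an unweighted, undirected graph $G$ is a \emph{$t$-spanner}, or has \emph{stretch} $t$, if the endpoints of every edge of $G$ are at distance at most $t$ in $H$~\cite{PS89}. For every integer $k$, every graph on $n$ vertices has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges~\cite{ADDJS93}, and this is optimal under the girth conjecture of Erd\H{o}s~\cite{Erd64}.

The usual constructions read the entire graph, which is wasteful when a user only cares about a few edges. \emph{Local computation algorithms}, introduced by Rubinfeld et al.~\cite{RTVX11} and Alon et al.~\cite{ARVX12}, compute each piece of the output on demand. Separate users never communicate, yet their answers must all describe the same solution. For spanners, the definition is as follows.

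\begin{defn}[\cite{LRR20,PRVY19}]
A \emph{local computation algorithm} (LCA) receives $n$, probe access to a graph $G$ on the vertex set $[n]$, and one edge of $G$, called the \emph{query}. It answers ``keep'' or ``drop''. All queries share one random tape and no other memory. For a fixed tape, the kept edges form the output subgraph $H$. The \emph{probe complexity} is the largest number of probes made on a query.
\end{defn}

We use the standard probes for graphs of unbounded degree~\cite{PRVY19,ACLP23}. A \emph{degree probe} returns $\deg(v)$, a \emph{neighbor probe} returns the $i$-th entry of the adjacency list of $v$, and a \emph{pair probe} tells whether $uv$ is an edge. In earlier work, a pair probe also returns the position of $v$ in the list of $u$. Our algorithm does not need this position, and our lower bound allows it.

\subsection{Prior Work and Our Results}

The goal is an LCA with the optimal stretch $2k-1$, the nearly optimal size $\tO(n^{1+1/k})$, and as few probes as possible.\footnote{Throughout, $k\ge2$ is a constant, and $\tO$, $\tilde\Omega$, $\tilde\Theta$ hide powers of $\log n$ that may depend on $k$.} Parter, Rubinfeld, Vakilian, and Yodpinyanee~\cite{PRVY19} gave such LCAs for $k\in\{2,3\}$ with $\tO(n^{1-1/(2k)})$ probes. Arviv, Chung, Levi, and Pyne~\cite{ACLP23} improved this to $\tO(n^{1-1/k})$ for the same two values of $k$. For larger $k$, both papers increase the stretch to $O(k^2)$, and their probe complexity depends on the maximum degree $\Delta$. The best such bound is $O(n^{2/3-(1.5-\alpha)/k}\Delta^2)$ for any constant $\alpha>0$~\cite{ACLP23}. As for lower bounds, Parter et al.\ showed that keeping $o(m)$ of the $m$ edges requires $\Omega(\min\{\sqrt n,n^2/m\})$ probes. This is tight for $k=2$, but leaves a polynomial gap already for $k=3$.

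To our knowledge, for no $k\ge4$ was an LCA with optimal stretch and size and $o(n)$ probes known on general graphs. Bodwin and Fleischmann~\cite{BF24} point to the obstacle, both for LCAs and for their related model of adjacency oracles. Stretch $3$ and stretch $5$ need only one level of clustering, while larger stretch needs deeper clusters, and it was unclear how to assign vertices to these in sublinear time.

\medskip

We resolve the problem for every constant $k$. Specifically, we give an LCA whose output is a $(2k-1)$-spanner with probability $1$ and has $O(n^{1+1/k}\log^2n)$ edges with high probability. It makes $O(n^{1-1/k}\log^{2k-1}n)$ probes on every query, on every graph (Theorem~\ref{thm:main}). For example, we obtain $7$-spanners with $\tO(n^{5/4})$ edges using $\tO(n^{3/4})$ probes. If $\tO(M)$ edges are allowed for some $M\ge n^{1+1/k}$, the number of probes drops to $\tO(n^2/M)$.

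Furthermore, we show that every LCA that preserves connectivity with at most $M\le n^2/100$ edges needs $\Omega(n^2/M)$ probes (Theorem~\ref{thm:lower}). Hence our whole trade-off is optimal up to polylogarithmic factors, and so is the $5$-spanner algorithm of~\cite{ACLP23}. In particular, for a given size, achieving the optimal stretch is essentially no harder than staying connected.

We note two respects in which earlier algorithms remain stronger. When $\Delta$ is small and $k$ is large, the algorithms with stretch $O(k^2)$ use fewer probes than ours. Also, the algorithms of~\cite{PRVY19,ACLP23} have explicit seeds of polylogarithmic length, whereas we use a fully random tape.

\subsection{Related Work}

\paragraph{Peeling and Hitting Sets}
A structure similar to ours appears in the algorithm of Chen, Narayanan, and Xu~\cite{CNX22} for differentially private distances in graphs with bounded weights. It peels off small balls whose radii are memoryless random variables, handles the remaining large balls with a random hitting set, and recurses. Its analysis uses optional stopping to compare the damage done by each step with the progress made in that step. We make a similar comparison, with probes in the role of the damage. We peel edges instead of vertices, and our memoryless clock runs against the volume of a ball instead of its radius.

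\paragraph{Spanner Constructions}
The use of nested random sets of centers, and the resulting proof of stretch $2k-1$, are due to Thorup and Zwick~\cite{TZ05} and Baswana and Sen~\cite{BS07}. Closely related constructions use exponential radii~\cite{MPVX15,EN19}. Testing membership in a cluster by a pair probe and splitting vertices into degree classes appear in~\cite{PRVY19,ACLP23}. Our way of sampling from a union of sets comes from the coverage algorithms of Karp, Luby, and Madras~\cite{KLM89}. What is new is a hierarchy of balls that are never listed, together with the accounting that makes it cheap to evaluate.

\paragraph{Local Sparse Spanning Subgraphs}
Levi, Ron, and Rubinfeld~\cite{LRR20} began the study of LCAs for connected subgraphs with $(1+\varepsilon)n$ edges, and proved an $\Omega(\sqrt n)$ lower bound. Lenzen and Levi~\cite{LL18} achieved $\tO(n^{2/3})$ probes for bounded degree, and Bodwin and Fleischmann~\cite{BF24} achieved $\tO(n)$ probes in general. We borrow from~\cite{LL18} the idea of testing several tapes to boost the success probability. Other work treats random graphs~\cite{BCM24} and expanders~\cite{PW26}.

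\subsection{Roadmap}

Section~\ref{sec:prelim} fixes notation and recalls two probabilistic tools. Section~\ref{sec:overview} explains the ideas behind both results. Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:upper} presents and analyzes the algorithm.

\section{Preliminaries}\label{sec:prelim}

All graphs are simple, undirected, and unweighted. We write $G=(V,E)$ for the input, $N(v)$ for the set of neighbors of $v$, and $d_H$ for the distance in a subgraph $H$. Logarithms are natural. Hidden constants may depend on $k$, and $n$ is assumed to be large in terms of $k$.

The tape consists of independent random variables addressed by name, so two queries that ask for the same variable see the same value. Only probes to $G$ are counted. We use the following Chernoff bounds.

\begin{theorem}[Chernoff Bounds]\label{thm:chernoff}
Let $X$ be a sum of independent $\{0,1\}$-valued random variables. If $\BE[X]\le a$, then $\BP(X\ge2a)\le e^{-a/3}$. If $\BE[X]\ge a$, then $\BP(X\le a/2)\le e^{-a/8}$.
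\end{theorem}

We also need optional stopping, in a form that permits an infinite stopping time.

\begin{lemma}[Optional Stopping]\label{lem:stopping}
Let $\cF_0\subseteq\cF_1\subseteq\cdots$ be a filtration, let $b\in\{1,2,\dots,\infty\}$ be a stopping time, and let $X_1,X_2,\dots$ be nonnegative random variables. For every $h\ge0$,
\[
\BE\Big[\sum_{h<i\le b}X_i\,\Big|\,\cF_h\Big]=\BE\Big[\sum_{h<i\le b}\BE[X_i\mid\cF_{i-1}]\,\Big|\,\cF_h\Big].
\]
\end{lemma}

\begin{proof}
The event $i\le b$ belongs to $\cF_{i-1}$, so the two sides agree term by term. Sum over $i$ using monotone convergence.
\end{proof}

In particular, if independent copies of a random experiment are run until the first success, then the expected total cost is the expected cost of one copy divided by its success probability. This is Wald's identity.

\section{Overview}\label{sec:overview}

\subsection{Lower Bound}

Take two dense graphs joined by a few crossing edges, and query one of these edges. If there are only two crossing edges, one of them must be kept. If there are many more than $M$, most must be dropped. To tell the two cases apart, the algorithm has to find an additional crossing edge, and a probe finds one with probability $O(M/n^2)$.

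\subsection{Algorithm}

Adding edges to a spanner cannot hurt its stretch, so a query that runs too long can simply answer ``keep''. It is therefore enough to design an LCA whose probes, \emph{summed over all edges}, number $\tO(n^2)$. Cutting off each query after $\tO(n^2/M)$ probes then adds at most $M$ edges.

Let $s=n^{1/k}$, and suppose for now that $G$ is $D$-regular with $D>s$. At level $j$, a vertex $y$ has a \emph{ball} $B_j(y)$ consisting of about $\tau_j=Ds^{j-1}$ vertices within distance $j$ of $y$. We start with $B_1(y)=N(y)$. A random hitting set $A_j$ of size $\tO(n/\tau_j)$ meets every such ball, and the spanner has a path of length at most $j$ from $y$ to each vertex of $A_j\cap B_j(y)$. To reach the next level, a vertex $x$ does the following.
\begin{enumerate}
\item Sample random neighbors and form the union $C(x)$ of their balls, stopping once the union has about $s\tau_j$ vertices.
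\item For each of the $\tO(s)$ vertices of $A_j\cap C(x)$, keep one edge that leads toward it.
\item Peel off every edge $xy$ for which most of $B_j(y)$ lies in $C(x)$. The hitting set meets $B_j(y)\cap C(x)$, so this edge has stretch at most $2j+1$.
\end{enumerate}
If the union stays small, then every edge at $x$ is eventually peeled off. Otherwise the union is large enough to be hit by $A_{j+1}$, and it becomes $B_{j+1}(x)$. A ball cannot have more than $n$ vertices, so no edge survives level $k-1$.

The difficulty is the number $b$ of samples in the first step. It can be as large as $D$, for instance when nearly all neighbors of $x$ lie in one clique. A direct simulation can lose a factor of $b$ at every level. We avoid this with two observations.

First, a ball never has to be listed. It is enough to test membership in it and to draw a random element from it, and for $N(y)$ each operation takes $O(1)$ probes. To decide whether an edge is peeled off, we use a few random elements of $B_j(y)$ in place of the elements of $A_j\cap B_j(y)$, which are much harder to find. The hitting set is consulted only for the query edge.

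Second, expensive balls are rarely needed. If $x$ requires $b$ samples, then its new ball is about $b$ times as expensive as the old ones, but only about an $s/b$ fraction of its edges survive. Likewise, a typical edge that is peeled off finds this out after about $s$ samples. Hence the cost summed over all edges grows by a factor of $\tO(s)$ per level, just as the balls do, and it is $\tO(n\tau_j)$ at level $j$. Testing all of $A_j$ against the ball of every query then costs $\tO(n^2)$ in total.

One issue remains: $x$ must know when to stop, and measuring the union after every sample would cost another factor of $s$. Instead, a memoryless clock rings at a rate proportional to the volume being added, and $x$ stops after $O(\log n)$ rings. Each step then has an expected cost proportional to its chance of ringing, so optional stopping bounds the total, much as in~\cite[Lemma 5.1]{CNX22}.

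\section{Lower Bound}\label{sec:lower}

The hard instances use an edge-switching gadget that is familiar from lower bounds for sublinear algorithms, see for example~\cite{ER18}.

\begin{theorem}\label{thm:lower}
Let $r=\lfloor n/4\rfloor$, and let $M\le r^2/6$ be a positive integer. Suppose that on every graph with $n$ vertices, with probability at least $2/3$, an LCA outputs a subgraph that has at most $M$ edges and the same connected components as the input. Then its probe complexity is at least $r^2/(72M)$.
\end{theorem}

\begin{proof}
For $X\in\{0,1\}^{r\times r}$, define a graph with vertices $u_i^a$ and $v_j^a$, where $i,j\in[r]$ and $a\in\{0,1\}$, and up to three isolated vertices. The $j$-th neighbor of $u_i^a$ is $v_j^{a\oplus X_{ij}}$, and the $i$-th neighbor of $v_j^a$ is $u_i^{a\oplus X_{ij}}$. The degrees do not depend on $X$, and every probe can be answered by reading at most one entry of $X$. Each entry equal to $1$ gives two \emph{crossing edges}, whose endpoints have different superscripts.

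Let $t=6M$. Choose a uniformly random position $p$ and a uniformly random set $S$ of $t-1$ other positions. In the first experiment $X$ has a $1$ only at $p$, and in the second it has ones exactly at $S\cup\{p\}$. In both experiments we query the two crossing edges of $p$, using the same tape. Let $\mathcal E$ be the event that at least one of them is kept.

In the first experiment these are the only crossing edges, so $\BP(\mathcal E)\ge2/3$. In the second, given $X$ and the tape, $p$ is uniform among $t$ positions. If the output has at most $M$ edges, then at most $M$ positions have a kept edge. Hence $\BP(\mathcal E)\le1/3+M/t=1/2$.

Let $Q$ be the probe complexity. The first experiment reads at most $2Q$ entries, chosen without reference to $S$, and each lies in $S$ with probability at most $(t-1)/(r^2-1)\le t/r^2$. Unless one of them lies in $S$, the two experiments run identically. Therefore $1/6\le2Qt/r^2$, which is the claim.
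\end{proof}

\begin{corollary}
Every LCA for $(2k-1)$-spanners with $\tO(n^{1+1/k})$ edges has probe complexity $\tilde\Omega(n^{1-1/k})$.
\end{corollary}

\section{Algorithm for General Graphs}\label{sec:upper}

Throughout this section, we set
\[
s=n^{1/k},\qquad \ell=\lceil30\log n\rceil,\qquad \mu=\frac{\ell}{2s}\le1.
\]

\subsection{Peeling Procedure}\label{subsec:peeling}

We first study a single level in isolation. Its input and its output are both of the following form.

\begin{defn}\label{def:system}
A \emph{ball system} consists of a set $F$ of ordered pairs of adjacent vertices, called \emph{live} pairs, and a nonempty set $B(y)\subseteq V$ for every $y$ that is the second entry of a live pair. It comes with three procedures that probe $G$:
\begin{itemize}
\item $\Live(x,y)$ decides whether $(x,y)\in F$, for adjacent $x$ and $y$.
\item $\In(y,w)$ decides whether $w\in B(y)$.
\item $\Draw(y)$ returns a random element of $B(y)$. We denote its distribution by $\pi_y$.
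\end{itemize}
The first two are deterministic, and the third uses randomness supplied by its caller. The last two are only called when $y$ has a ball. The system is \emph{$(\tau,\kappa)$-flat} if $1/(\kappa\tau)\le\pi_y(w)\le1/\tau$ for every ball $B(y)$ and every $w\in B(y)$.

The \emph{cost} $c(x,y)$ of an ordered pair of adjacent vertices is $2$ plus the number of probes of $\Live(x,y)$. If the pair is live, we also add the maximum over $w$ of the number of probes of $\In(y,w)$, and the expected number of probes of $\Draw(y)$.
\end{defn}

A ball in a $(\tau,\kappa)$-flat system has at least $\tau$ elements. In particular, such a system has no live pairs if $\tau>n$.

Fix a ball system with finite costs. Call a vertex \emph{active} if it is the first entry of a live pair. For each active $x$, the tape provides an infinite sequence $z_1,z_2,\dots$ of independent uniformly random neighbors of $x$. We refer to the index $i$ as a \emph{slot}, and set
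\[
S_i=\begin{cases}B(z_i)&\text{if }(x,z_i)\in F,\\ \emptyset&\text{otherwise,}\end{cases}
\qquad U_i=S_1\cup\dots\cup S_i,\qquad U_0=\emptyset.
\]
To test whether $w\in S_i$, we find $z_i$ with two probes, call $\Live(x,z_i)$, and, if the pair is live, call $\In(z_i,w)$. This takes at most $c_i:=c(x,z_i)$ probes.

The procedure $\Trial(x,i)$ in Algorithm~\ref{alg:peel} draws an element of $S_i$ and succeeds if this element is outside $U_{i-1}$. Each slot is \emph{marked} independently with probability $\mu$. For each marked slot $i$, the tape fixes independent randomness for one run of $\Trial(x,i)$, and the slot \emph{rings} if this run succeeds. Let $b$ be the $\ell$-th slot that rings, with $b=\infty$ if there is none. The \emph{cover} of $x$ is $C(x)=U_b$.

For $w\in C(x)$, let $i(w)$ be the first slot with $w\in S_{i(w)}$. The procedure $\Find(x,w)$ returns $z_{i(w)}$ if $w\in C(x)$, and returns $\bot$ otherwise. We only call it when $b<\infty$ or when $w\in B(y)$ for a live pair $(x,y)$. In the latter case $y$ almost surely appears in some slot, so the call terminates.

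Finally, for every live pair $(x,y)$, the tape fixes independent randomness for $\ell$ runs of $\Draw(y)$. Their outputs are the \emph{witnesses} of the pair. The pair is \emph{peeled off} if all its witnesses lie in $C(x)$, and it \emph{survives} otherwise. The \emph{derived system} has the live pairs and balls
\[
F'=\{(y,x):(x,y)\in F\text{ survives}\},\qquad B'(x)=C(x),
\]
and the procedures $\Live'$, $\In'$, $\Draw'$ of Algorithm~\ref{alg:peel}. Note that the surviving pairs are reversed. Also, if some pair $(x,y)$ survives, then almost surely $b<\infty$ at $x$. Once the tape is fixed, $\Live'$ and $\In'$ are deterministic, as required.

\begin{algorithm}
\caption{}\label{alg:peel}
\begin{algorithmic}[1]
\Procedure{Trial}{$x,i$}
  \State Find $z_i$. If $\Live(x,z_i)$ is false, \textbf{fail}
  \State $w\gets\Draw(z_i)$
  \For{$h=1,\dots,i-1$}
    \State If $w\in S_h$, \textbf{fail}
  \EndFor
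  \State \textbf{Return} $w$ \Comment{Success}
\EndProcedure
\Procedure{Find}{$x,w$}
  \For{$i=1,2,\dots$}
    \State If $w\in S_i$, \textbf{return} $z_i$
    \State If slot $i$ is marked, run its fixed trial. If this is the $\ell$-th ring, \textbf{return} $\bot$
  \EndFor
\EndProcedure
\Procedure{Live$'$}{$y,x$}
  \State If $\Live(x,y)$ is false, \textbf{return} false
  \State Compute the witnesses of $(x,y)$
  \State \textbf{Return} whether $\Find(x,w)=\bot$ for some witness $w$
\EndProcedure
\Procedure{In$'$}{$x,w$}
  \State \textbf{Return} whether $\Find(x,w)\ne\bot$
\EndProcedure
\Procedure{Draw$'$}{$x$}
  \State Compute $b$ by running the fixed trials of the marked slots in order
  \Loop \Comment{Every round uses fresh randomness from the caller}
    \State Pick $i\in[b]$ uniformly and run $\Trial(x,i)$. If it succeeds, \textbf{return} its output
  \EndLoop
\EndProcedure
\end{algorithmic}
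\end{algorithm}

We now analyze one active vertex $x$. Let $\nu_i=\pi_{z_i}$ if $(x,z_i)$ is live, and let $\nu_i$ be the zero measure otherwise. Given the slots, $\Trial(x,i)$ succeeds with probability $\rho_i:=\nu_i(V\setminus U_{i-1})$. Define
\begin{equation}\label{eq:R}
R:=\sum_{i\le b}\rho_i=\sum_{w\in C(x)}\nu_{i(w)}(w).
\end{equation}
We call $x$ \emph{typical} if $R\le4s$ and, in addition, $R\ge s$ in case $b<\infty$.

\begin{lemma}\label{lem:typical}
An active vertex is typical with probability at least $1-2n^{-5}$.
\end{lemma}

\begin{proof}
Condition on $z_1,z_2,\dots$. The slots now ring independently, slot $i$ with probability $\mu\rho_i$, and at most $n$ of the $\rho_i$ are nonzero. Write $R_i=\rho_1+\dots+\rho_i$.

If $b<\infty$ and $R<s$, then at least $\ell$ of the slots with $R_i<s$ ring. The expected number that ring is at most $\mu s=\ell/2$, so this has probability at most $e^{-\ell/6}$.

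If $R>4s$, then $R_i>4s$ for some $i$, and at most $\ell-1$ of the slots with $R_i\le4s$ ring. Since every $\rho_i\le1$, the expected number that ring is at least $\mu(4s-1)\ge2\ell-1$. So this has probability at most $e^{-(2\ell-1)/8}\le e^{-\ell/6}$. Finally, $e^{-\ell/6}\le n^{-5}$.
\end{proof}

Next we bound the number of probes. Let
\[
\bar c=\frac1{\deg(x)}\sum_{y\in N(x)}c(x,y),\qquad
q_i=\frac1{\deg(x)}\sum_{y:(x,y)\in F}\pi_y(V\setminus U_{i-1}).
\]
The sequence $q_i$ is nonincreasing. A trial examines slot $h$ only if the element it drew lies outside $U_{h-1}$. Hence, given the slots, the expected number of probes of $\Trial(x,i)$ is at most
\[
\theta_i:=c_i+\sum_{h<i}c_h\,\nu_i(V\setminus U_{h-1}).
\]
Let $\hat c_i$ be $c_i$ plus, if slot $i$ is marked, the actual number of probes of its fixed trial. Then the number of probes $f(x,w)$ of $\Find(x,w)$ is at most $\sum_{i\le b}\one[w\notin U_{i-1}]\,\hat c_i$. Consequently,
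\begin{equation}\label{eq:find}
\sum_{y:(x,y)\in F}\ \sum_{w\in B(y)}\pi_y(w)f(x,w)\le\deg(x)\,\Phi(x),\qquad\text{where }\Phi(x):=\sum_{i\le b}q_i\hat c_i.
\end{equation}
The following lemma is the heart of the analysis. Its bounds do not depend on the size of $b$.

\begin{lemma}\label{lem:cost}
Suppose that the system is $(\tau,\kappa)$-flat, and let $\Gamma=\min\{2s,n/\tau\}$. For every active $x$,
\[
\BE\Big[\sum_{i\le b}q_i\theta_i\Big]\le2\Gamma^2\bar c
\qquad\text{and}\qquad
\BE[\Phi(x)]\le3\ell\,\Gamma\bar c.
\]
\end{lemma}

\begin{proof}
Since a ball exists, $\tau\le n$ and $\Gamma\ge1$. Let $\cF_i$ be generated by the neighbors, marks, and fixed trials of the first $i$ slots. Then $b$ is a stopping time, and $q_i=\BE[\rho_i\mid\cF_{i-1}]$ is determined by $\cF_{i-1}$. We claim that for every $h\ge0$,
\begin{equation}\label{eq:progress}
\BE\Big[\sum_{h<i\le b}q_i\,\Big|\,\cF_h\Big]\le\Gamma.
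\end{equation}
Given $\cF_{i-1}$, slot $i$ rings with probability $\mu q_i$, and at most $\ell$ slots up to $b$ ring. By Lemma~\ref{lem:stopping}, the left side of \eqref{eq:progress} is at most $\ell/\mu=2s$. Moreover, $R\le n/\tau$ always holds, by \eqref{eq:R} and flatness. Applying Lemma~\ref{lem:stopping} to the $\rho_i$ shows that the left side is also at most $n/\tau$. This proves \eqref{eq:progress}.

Since $z_i$ is independent of $\cF_{i-1}$, we have
\[
\BE[c_i\mid\cF_{i-1}]=\bar c
\qquad\text{and}\qquad
\BE[\theta_i\mid\cF_{i-1}]=\bar c+\sum_{h<i}q_hc_h.
\]
By Lemma~\ref{lem:stopping} and \eqref{eq:progress}, the first identity gives $\BE[\sum_{i\le b}q_ic_i]\le\Gamma\bar c$. The second gives
\[
\BE\Big[\sum_{i\le b}q_i\theta_i\Big]
=\bar c\cdot\BE\Big[\sum_{i\le b}q_i\Big]+\BE\Big[\sum_{h\le b}q_hc_h\sum_{h<i\le b}q_i\Big]
\le\Gamma\bar c+\Gamma\cdot\BE\Big[\sum_{h\le b}q_hc_h\Big]\le2\Gamma^2\bar c,
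\]
where the first inequality conditions on $\cF_h$ and applies \eqref{eq:progress} to the inner sum.

Finally, $\BE[\hat c_i\mid\cF_{i-1}]\le\bar c+\mu\,\BE[\theta_i\mid\cF_{i-1}]$. Hence $\BE[\Phi(x)]\le\Gamma\bar c+2\mu\Gamma^2\bar c\le3\ell\,\Gamma\bar c$, because $\mu\Gamma\le\ell$.
\end{proof}

We can now compare the derived system with the original one. Let $P$ be a set of ordered pairs of adjacent vertices that is closed under reversal and contains $(x,y)$ whenever $x$ is active and $y\in N(x)$. Let $W$ and $W'$ be the total cost of the pairs in $P$ in the original and the derived system, respectively. Note that
\begin{equation}\label{eq:sum}
\sum_{x\text{ active}}\deg(x)\,\bar c(x)\le W,
\end{equation}
where $\bar c(x)$ is the value of $\bar c$ at $x$.

\begin{proposition}\label{prop:derived}
Suppose that the system is $(\tau,\kappa)$-flat, and let $\mathcal T$ be the event that all active vertices are typical. On $\mathcal T$, the derived system is $(s\tau,4\kappa)$-flat. Moreover, $\BE[W'\one_{\mathcal T}]\le20\ell^2s\,W$.
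\end{proposition}

\begin{proof}
Let $x$ have a ball in the derived system, so that $b<\infty$. One round of $\Draw'(x)$ outputs a given $w\in C(x)$ with probability $\nu_{i(w)}(w)/b$. By \eqref{eq:R}, the output distribution is therefore $\pi'_x(w)=\nu_{i(w)}(w)/R$. On $\mathcal T$ we have $s\le R\le4s$, which gives flatness.

We split $W'$ into three parts. The first consists of the additive $2$ in each cost, together with the calls that $\Live'$ makes directly to $\Live$ and $\Draw$. Since $P$ is closed under reversal, this part has expectation at most $\ell W$.

The second part consists of the calls that $\Live'$ makes to $\Find$. The witnesses are independent of the slots, marks, and fixed trials. By \eqref{eq:find}, Lemma~\ref{lem:cost}, and \eqref{eq:sum}, this part has expectation at most $3\ell^2\Gamma W$.

The third part is the cost of $\In'(x,\cdot)$ and $\Draw'(x)$, paid once for each surviving pair $(x,y)$. Fix the slots, marks, and fixed trials of a typical $x$ with $b<\infty$. A call to $\In'$ makes at most $\sum_{i\le b}\hat c_i$ probes, and so does the computation of $b$. By Wald's identity, the loop in $\Draw'$ makes at most $\sum_{i\le b}\theta_i/R\le\sum_{i\le b}\theta_i/s$ probes in expectation. By a union bound over the witnesses, the expected number of surviving pairs $(x,y)$ is at most $\ell\deg(x)\,q_{b+1}$. Since $q_{b+1}\le q_i$ for all $i\le b$, the expected contribution of $x$ is at most
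\[
\ell\deg(x)\,q_{b+1}\sum_{i\le b}\Big(2\hat c_i+\frac{\theta_i}{s}\Big)
\le\ell\deg(x)\Big(2\Phi(x)+\frac1s\sum_{i\le b}q_i\theta_i\Big).
\]
By Lemma~\ref{lem:cost}, \eqref{eq:sum}, and $\Gamma\le2s$, the third part, restricted to $\mathcal T$, has expectation at most $\ell(6\ell+4)\Gamma W$.

If there are no live pairs, only the first part is present. Otherwise $\Gamma\ge1$, and the three parts add up to at most $(9\ell^2+5\ell)\Gamma W\le20\ell^2s\,W$.
\end{proof}

\subsection{Algorithm}\label{subsec:algorithm}

The \emph{class} of a non-isolated vertex $v$ is the power of two $D$ with $D\le\deg(v)<2D$. We write $x\prec y$ if $(\deg(x),x)$ is lexicographically smaller than $(\deg(y),y)$. The class of an edge is the class of its $\prec$-larger endpoint. Edges of class at most $s$ are always kept.

Fix a class $D$ with $s<D\le n$. All objects defined next depend on $D$, which we omit from the notation. Let $\tau_j=Ds^{j-1}$, and let $J$ be the largest $j$ with $\tau_j\le n$. Since $\tau_k>s^k=n$, we have $1\le J\le k-1$.

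System $1$ has the live pairs and balls
\[
F_1=\{(x,y):xy\in E,\ x\prec y,\ y\text{ has class }D\},\qquad B_1(y)=N(y).
\]
Here $\Live_1$ makes two degree probes, $\In_1$ makes one pair probe, and $\Draw_1$ returns a uniformly random neighbor using two probes. This system is $(\tau_1,2)$-flat, and every cost is at most $7$. For $1\le j\le J$, system $j+1$ is derived from system $j$, using a separate part of the tape. We write $\Find_j$ and $C_j(x)$ for the procedure and the covers of this derivation, so that $B_{j+1}(x)=C_j(x)$. System $J+1$ is used only in the analysis.

Another part of the tape holds independent uniformly random vertices $a_1,a_2,\dots$. The hitting sets are
\[
A_j=\{a_1,\dots,a_{L_j}\},\qquad\text{where }L_j=\Big\lceil\frac{\ell n}{\tau_j}\Big\rceil\le\frac{2\ell n}{\tau_j}\quad(1\le j\le J).
\]
Thus $A_1\supseteq A_2\supseteq\cdots$, and a fixed vertex lies in $A_j$ with probability at most $2\ell/\tau_j$. The hitting sets are independent of all the ball systems.

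Algorithm~\ref{alg:query} answers a query. At each level at which the edge is live, it keeps the edge if it is the first step toward some vertex of the hitting set. It drops the edge only after exhibiting a vertex of the hitting set that is close to both endpoints. We let $H$ be the set of kept edges, and $T$ the total number of probes made when every edge is queried once.

\begin{algorithm}
\caption{}\label{alg:query}
\begin{algorithmic}[1]
\Procedure{Query}{$xy$} \Comment{Name the endpoints so that $x\prec y$}
  \State Let $D$ be the class of $y$. If $D\le s$, \textbf{return} keep \label{line:light}
  \State If one endpoint has a class $D'>s$ and the other is in the set $A_1$ of class $D'$, \textbf{return} keep \label{line:star}
  \State $\mathit{spanned}\gets$ false
  \For{$j=1,\dots,J$} \Comment{Use the systems and hitting sets of class $D$}
    \State If $\Live_j(x,y)$ is false, leave the loop
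    \For{each $w\in A_j$ for which $\In_j(y,w)$ is true}
      \State $z\gets\Find_j(x,w)$
      \State If $z=y$, \textbf{return} keep \label{line:first}
      \State If $z\ne\bot$, set $\mathit{spanned}\gets$ true
    \EndFor
    \State Swap the names $x$ and $y$ \Comment{Surviving pairs are reversed}
  \EndFor
  \State \textbf{Return} drop if $\mathit{spanned}$ is true, and keep otherwise \label{line:last}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Stretch Analysis}\label{subsec:stretch}

The stretch does not depend on any random event going well.

\begin{proposition}\label{prop:paths}
Fix a class $D>s$, a level $j\le J$, and a vertex $w\in A_j$.
\begin{enumerate}
\item If $y$ has a ball in system $j$ and $w\in B_j(y)$, then $d_H(y,w)\le j$.
\item If $x$ is active in system $j$ and $w\in C_j(x)$, then $d_H(x,w)\le j+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
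For $j=1$, the first statement holds because of Line~\ref{line:star}. Suppose that the first statement holds at level $j$, and let $w\in A_j\cap C_j(x)$. Then $z=\Find_j(x,w)$ satisfies $(x,z)\in F_j$ and $w\in B_j(z)$. The edge $xz$ has class $D$, and it is live, with alternating orientations, at levels $1,\dots,j$. Its query therefore answers keep on Line~\ref{line:first} at level $j$, unless it has already answered keep. So $d_H(x,w)\le1+d_H(z,w)\le j+1$, which is the second statement. The second statement at level $j$ implies the first at level $j+1$, since $B_{j+1}(x)=C_j(x)$ and $A_{j+1}\subseteq A_j$.
\end{proof}

\begin{theorem}\label{thm:stretch}
With probability $1$, every query terminates and $H$ is a $(2k-1)$-spanner of $G$.
\end{theorem}

\begin{proof}
By induction on $j$, the costs of system $j$ are almost surely finite: calls to $\Find$ terminate as explained in Section~\ref{subsec:peeling}, and $R>0$ whenever $b<\infty$. So every query terminates. If an edge is dropped, then for some level $j\le J$ and some orientation $(x,y)\in F_j$ of the edge, there is a vertex $w\in A_j\cap B_j(y)\cap C_j(x)$. By Proposition~\ref{prop:paths}, $d_H(x,y)\le2j+1\le2k-1$.
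\end{proof}

\subsection{Size and Probe Analysis}\label{subsec:size}

For a fixed class, let $\cG_j$ be the event that all active vertices are typical in each of the derivations from systems $1,\dots,j-1$. This event is determined by the part of the tape that defines system $j$. By Proposition~\ref{prop:derived}, system $j$ is $(\tau_j,4^j)$-flat on $\cG_j$. Let $\cG$ be the event that $\cG_{J+1}$ holds for every class. There are $O(\log n)$ classes, so Lemma~\ref{lem:typical} gives $\BP(\cG)\ge1-n^{-3}$.

\begin{proposition}\label{prop:size}
We have $\BE[\,|H|\,\one_\cG]=O(n^{1+1/k}\log^2n)$.
\end{proposition}

\begin{proof}
We count the edges according to the line that keeps them. Both endpoints of an edge kept on Line~\ref{line:light} have degree less than $2s$, so there are at most $ns$ such edges. A vertex of class $D'$ has at most $2D'\cdot2\ell/D'=4\ell$ neighbors in the corresponding set $A_1$ in expectation. Thus Line~\ref{line:star} keeps $O(n\ell)$ edges in expectation.

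For a given class and level, each edge kept on Line~\ref{line:first} joins an active $x$ to $\Find_j(x,w)$ for some $w\in A_j\cap C_j(x)$. On $\cG$, flatness and \eqref{eq:R} give $|C_j(x)|\le4^j\tau_jR\le4^{j+1}s\tau_j$. Since $A_j$ is independent of the systems, the expected number of these edges is at most $n\cdot4^{j+1}s\tau_j\cdot2\ell/\tau_j=O(ns\ell)$. Summing over classes and levels gives $O(ns\log^2n)$.

It remains to consider Line~\ref{line:last}. On $\cG$ we have $F_{J+1}=\emptyset$, because system $J+1$ is flat and $\tau_{J+1}>n$. So an edge kept on this line has an orientation $(x,y)\in F_j$ that is peeled off at some level $j\le J$, although $A_j$ misses $B_j(y)\cap C_j(x)$. Fix an outcome of system $j$ in $\cG_j$, and fix the cover $C_j(x)$. If $\pi_y(C_j(x))\le1/2$, then the pair is peeled off with probability at most $2^{-\ell}$. Otherwise $|B_j(y)\cap C_j(x)|\ge\tau_j/2$ by flatness, and $A_j$ misses this set with probability at most $(1-\tau_j/(2n))^{L_j}\le e^{-\ell/2}$. Summing over edges and levels, the expected number of such edges is at most $kn^2e^{-\ell/2}<1$.
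\end{proof}

\begin{proposition}\label{prop:total}
We have $\BE[T\,\one_\cG]=O(n^2\log^{2k-1}n)$.
\end{proposition}

\begin{proof}
Outside its main loop, a query makes $O(1)$ probes. Fix a class $D>s$, and let $P$ be the set of ordered pairs of adjacent vertices at least one of which has degree less than $2D$. Then $|P|\le4nD$, and $P$ is closed under reversal. Both endpoints of an edge of class $D$ have degree less than $2D$, so $P$ is a valid choice in Proposition~\ref{prop:derived} at every level. Let $W_j$ be the total cost of $P$ in system $j$. We have $W_1\le28n\tau_1$, and by induction using Proposition~\ref{prop:derived},
\begin{equation}\label{eq:W}
\BE[W_j\one_{\cG_j}]\le28\,(20\ell^2)^{j-1}\,n\tau_j.
\end{equation}

Now fix an outcome of system $j$ in $\cG_j$, and consider iteration $j$ of all queries of class $D$ together. The calls to $\Live_j$ and $\In_j$ make at most $L_jW_j\le2\ell(n/\tau_j)W_j$ probes. For a live pair $(x,y)$ and a vertex $w\in B_j(y)$, the call $\Find_j(x,w)$ is made only if $w\in A_j$. This has probability at most $2\ell/\tau_j\le2\ell\cdot4^j\pi_y(w)$, independently of the slots, marks, and fixed trials of $x$. By \eqref{eq:find}, Lemma~\ref{lem:cost}, and \eqref{eq:sum}, the expected number of probes in these calls is at most
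\[
2\ell\cdot4^j\sum_{x\text{ active}}\deg(x)\,\BE[\Phi(x)]\le6\ell^2\cdot4^j\cdot\frac n{\tau_j}\,W_j.
\]
Combining this with \eqref{eq:W}, iteration $j$ contributes $O(\ell^{2j}n^2)$ to $\BE[T\,\one_\cG]$. The claim follows by summing over the levels $j\le k-1$ and the $O(\log n)$ classes.
\end{proof}

For a sufficiently large constant $K\ge1$, set
\[
M_0=Kn^{1+1/k}\log^2n,\qquad T_0=Kn^2\log^{2k-1}n.
\]
Call a tape \emph{good} if $|H|\le M_0$ and $T\le T_0$. By the last two propositions and Markov's inequality, a tape is good with probability at least $3/4$. We finish by turning the bound on the total number of probes into a bound for each query, and by boosting the success probability.

\begin{theorem}\label{thm:main}
For every constant $k\ge2$ and every $M$ with $M_0\le M\le n^2$, there is an LCA with the following guarantees on every graph with $n$ vertices. Its output is a $(2k-1)$-spanner with probability $1$, and has at most $32M$ edges with probability at least $1-n^{-10}$. Each query makes
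\[
O\Big(\frac{n^2}{M}\log^{2k+1}n\Big)
\]
probes. In particular, taking $M=M_0$ gives $O(n^{1+1/k}\log^2n)$ edges and $O(n^{1-1/k}\log^{2k-1}n)$ probes.
\end{theorem}

\begin{proof}
The \emph{truncated} algorithm runs Algorithm~\ref{alg:query}, but stops and answers keep if more than $T_0/M$ probes would be needed. Its output $H^+$ contains $H$, so it is a $(2k-1)$-spanner by Theorem~\ref{thm:stretch}. On a good tape at most $M$ queries are stopped, and hence $|H^+|\le2M$.

We test a tape as follows. Sample $t=\lceil\ell n^2/M\rceil$ independent uniform pairs from $V\times V$. Make a pair probe for each, and run the truncated algorithm on those that are edges. Let $X$ be the number of samples that belong to $H^+$, so that $\BE[X]=2t|H^+|/n^2$. Reject the tape as soon as the test would exceed $24tT_0/n^2$ probes, and also reject it if $X>32tM/n^2$. Otherwise, accept it.

On a good tape, the complete test makes at most $t(1+2T_0/n^2)\le3tT_0/n^2$ probes in expectation, and $\BE[X]\le4tM/n^2$. By Markov's inequality, a good tape is accepted with probability at least $3/4$. Thus a random tape is accepted with probability more than $1/2$. On the other hand, if $|H^+|>32M$, then $\BE[X]\ge64tM/n^2\ge64\ell$. By Theorem~\ref{thm:chernoff}, such a tape is accepted with probability at most $e^{-8\ell}$.

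The final LCA tests $\ell$ independent tapes and answers the query with the truncated algorithm on the first accepted one. If none is accepted, it answers keep. The tests use only shared randomness and do not depend on the query, so all queries select the same tape. The output is therefore a $(2k-1)$-spanner, and it has more than $32M$ edges with probability at most $2^{-\ell}+\ell e^{-8\ell}\le n^{-10}$. Since $t\le2\ell n^2/M$, each query makes at most
\[
\ell\cdot\frac{24tT_0}{n^2}+\frac{T_0}{M}\le\frac{49\ell^2T_0}{M}=O\Big(\frac{n^2}{M}\log^{2k+1}n\Big)
\]
probes.
\end{proof}

Together, Theorems~\ref{thm:lower} and~\ref{thm:main} show that, for every constant $k\ge2$, the probe complexity of computing a $(2k-1)$-spanner with $\tO(n^{1+1/k})$ edges locally is $\tilde\Theta(n^{1-1/k})$.

\end{document}
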